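\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Martingale Problems with Arbitrary L\'evy Measures]{Martingale Problems with H\"older Coefficients\\ and Arbitrary L\'evy Measures}
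\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Martingale problem, L\'evy generator, uniqueness in law, entropy, coupling, stochastic partial differential equation}

\begin{abstract}
We prove a well-posedness theorem for L\'evy-type martingale problems which needs no scaling property, no lower bound on the symbol and no transition densities. On \(\R^d\) it is enough that the L\'evy processes frozen at two points can be coupled so that the exponent of their difference is small, in a H\"older sense, relative to the real part of the symbol. In particular, a symmetric jump kernel \(k(x,y)\nu(\dd y)\), with \(k\) H\"older continuous in \(x\) and bounded between positive constants, gives a well-posed problem for every L\'evy measure \(\nu\). The theorem extends to cylindrical martingale problems on Hilbert spaces under a spectral condition. Counterexamples show that a spectral condition is needed, and that without symmetry uniqueness can fail on \(\R^5\) even for continuously differentiable \(k\).
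\end{abstract}

\maketitle

\section{Introduction}
We study the martingale problem (MP) for a L\'evy-type generator whose leading part depends on the state in a H\"older continuous way. The state space is \(\R^d\) or a separable Hilbert space, and the generator may contain an unbounded linear drift.

Criens \cite{Cr} proved a Cameron-Martin-Girsanov theorem for cylindrical MPs. It transfers well-posedness from a jump kernel \(K\) to a kernel \(YK\) when \(\int(1-\sqrt Y)^2\dd K\) is bounded. The two laws are then locally equivalent, so the leading part of the generator stays the same. The harder question is what happens when this part varies. The basic example is
\begin{equation}\label{eq:basic}
\cK f(x)=\frac12\int\big(f(x+y)+f(x-y)-2f(x)\big)k(x,y)\nu(\dd y),\qquad x\in\R^d,
\end{equation}
where \(k\) is H\"older continuous in \(x\) and bounded between positive constants. The uniqueness theorems for \eqref{eq:basic} that we know of impose structural conditions on \(\nu\). We show that none is needed. The measure \(\nu\) may be singular, purely atomic or lacunary, and its order may change with the direction and the scale.

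This is a special case of a general criterion. Let \(\psi_x\) be the exponent of the L\'evy process obtained by freezing the coefficients at \(x\). Suppose that the processes frozen at \(x\) and \(x'\) can be coupled so that their difference has an exponent \(\phi_{x,x'}\) with
\begin{equation}\label{eq:intro}
|\phi_{x,x'}(\xi)|\le C\|x-x'\|^\beta\big(1+\re\psi_x(\xi)\big)
\end{equation}
for some \(\beta>0\). We prove that on \(\R^d\), for bounded characteristics, this implies well-posedness. State-dependent diffusion matrices, jump intensities and jump directions are covered together, and a slightly weaker form of \eqref{eq:intro} also covers variable orders.

The results are stated in Section \ref{sec:main}. Section \ref{sec:wp} contains the criterion, on Hilbert spaces and on \(\R^d\). In Section \ref{sec:appl} we apply it to \eqref{eq:basic}, to degenerate stochastic differential equations, to stochastic partial differential equations (SPDEs) and to rough Volterra equations. Section \ref{sec:counter} contains two counterexamples.

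We now relate this to earlier work. MPs for L\'evy generators were studied by Stroock \cite{Str} when there is a non-degenerate diffusion part. Stable-like operators are treated in \cite{Kom,Bass,BT,MP}, singular stable kernels in \cite{BC,KKS}, and kernels with weak scaling properties in \cite{GS}. On the level of symbols, Hoh \cite{Hoh} assumes a polynomial lower bound and many derivatives in \(x\), and K\"uhn \cite{Ku} assumes H\"older continuity in \(x\) together with a holomorphic extension in \(\xi\). Couplings of L\'evy measures are used in \cite{Kol,GMS} under Wasserstein-Lipschitz conditions. Kallsen and Kr\"uhner \cite{KK} show that smoothness of the symbol alone does not give uniqueness. In infinite dimensions, H\"older continuous Gaussian coefficients are studied in \cite{Z,ABGP}, and Han \cite{Han} recently reached every H\"older exponent for the heat equation with space-time white noise. That equation is outside our spectral condition. We also do not recover the heat kernel bounds, the weaker moduli of continuity or the supercritical drifts which are available in stable-like settings.

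The proofs are in Section \ref{sec:pf}. As in \cite{SV}, we freeze the coefficients. The difficulty is to find a regularity estimate for the frozen process when nothing is known about its law. The multiplier theorem of Ba\~nuelos and Bogdan \cite{BB} is an \(L^p\) estimate of this universal kind, for symmetric kernels with a common reference measure. We derive an estimate in total variation from entropy. After adding an independent Gaussian variable of size \(\tau\), a L\'evy process in \(\R^d\) can gain only \(O(\log(1/\tau))\) entropy in unit time. The rate of this gain dominates the Dirichlet energy of the square root of the density. By Plancherel's theorem, such energies can be compared through \eqref{eq:intro}, and they control the action of a difference of generators. The result is maximal regularity up to a logarithmic loss, which any H\"older modulus absorbs. Bounding the effect of a shift by an entropy increment is an idea from the theory of random walks, see \cite{KV,BDKY}.

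\section{Martingale Problems and Couplings}
Let \(\bH\) be a real separable Hilbert space. An \emph{exponent} on \(\bH\) is a function
\[
\psi(\xi)=-i\la b,\xi\ra+\tfrac12\la a\xi,\xi\ra+\int\big(1-e^{i\la\xi,y\ra}+i\la\xi,y\ra\big)F(\dd y),
\]
where \(b\in\bH\), the operator \(a\) is positive and of trace class, and \(F\) is a measure on \(\bH\setminus\{0\}\) with \(\int\|y\|^2F(\dd y)<\infty\). It belongs to a L\'evy process \(L\) with \(E[e^{i\la\xi,L_t\ra}]=e^{-t\psi(\xi)}\). We set \(\cov\psi\triangleq a+\int y\otimes y\,F(\dd y)\), and call \(\psi\) \emph{dominated} by an operator \(Q\) if \(b\otimes b+\cov\psi\le Q\). In this case \(|\psi(\xi)|\le1+\la Q\xi,\xi\ra\).

\begin{definition}
We call \(\phi\) a \emph{difference exponent} for \(\psi_1\) and \(\psi_2\) if there is a L\'evy process \((L^1,L^2)\) in \(\bH\times\bH\) such that \(L^1\), \(L^2\) and \(L^1-L^2\) have the exponents \(\psi_1\), \(\psi_2\) and \(\phi\).
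\end{definition}

We use two couplings, and independent sums of them.
\begin{enumerate}
\item[(C1)] \emph{Common noise.} If \(\psi_j(\xi)=\psi(\sigma_j^*\xi)\), we can take \(\phi(\xi)=\psi((\sigma_1-\sigma_2)^*\xi)\).
\item[(C2)] \emph{Common jumps.} Two pure jump processes with L\'evy measures \(k_1\nu\) and \(k_2\nu\) can share the jumps with intensity \((k_1\wedge k_2)\nu\). In the symmetric case this gives \(\phi(\xi)=\int(1-\cos\la\xi,y\ra)|k_1-k_2|(y)\,\nu(\dd y)\).
\end{enumerate}
The identity \(1-uv=(1-u)+(1-v)-(1-u)(1-v)\) and the Cauchy-Schwarz inequality show that every difference exponent satisfies
\begin{equation}\label{eq:symb}
|\psi_1-\psi_2|\le|\phi|+2\sqrt{\re\phi\,\re\psi_2}.
\end{equation}

The parameters of our MP are the generator \(A\) of a \(C_0\)-semigroup \(S\) on \(\bH\) with \(\|S_t\|\le e^{\omega t}\), a family \((\psi_x)_{x\in\bH}\) of exponents with Borel triplets \((b(x),a(x),K(x,\dd y))\), and a Borel kernel \(K'\) with \(\sup_xK'(x,\bH)<\infty\). The kernel \(K'\) accounts for large jumps, and we assume nothing else about it. For \(f=g(\la\cdot,\xi_1\ra,\dots,\la\cdot,\xi_n\ra)\) with \(g\in C_c^2(\R^n)\) and \(\xi_j\in D(A^*)\), we set
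\begin{align*}
\cK f(x)\triangleq{}&\la x,A^*\nabla f(x)\ra+\la b(x),\nabla f(x)\ra+\tfrac12\tr\big(a(x)\nabla^2f(x)\big)\\
&+\int\big(f(x+y)-f(x)-\la y,\nabla f(x)\ra\big)K(x,\dd y)\\
&+\int\big(f(x+y)-f(x)\big)K'(x,\dd y).
\end{align*}

\begin{definition}
A probability measure on \(D([0,\infty),\bH)\) solves the MP \((A,\psi,K')\) with initial value \(x\) if the coordinate process \(X\) starts at \(x\) and \(f(X)-\int_0^\cdot\cK f(X_s)\dd s\) is a local martingale for all such \(f\). The MP is \emph{well-posed} if it has exactly one solution for each \(x\in\bH\).
\end{definition}

Up to the choice of truncation function, this is the conservative MP of \cite{Cr}. By \cite[Theorem 3.2]{Cr}, the solutions of a well-posed MP depend measurably on \(x\) and form a strong Markov family.

If \(K'=0\), the \emph{Euler scheme} is \(X^n_t\triangleq S_tx+\int_0^tS_{t-s}\dd M^n_s\). Here, given the past up to time \(j/n\), the process \(M^n\) evolves on \([j/n,(j+1)/n]\) as a L\'evy process with exponent \(\psi_{z}\), \(z=X^n_{j/n}\).

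\section{Main Results}\label{sec:main}
\subsection{Well-Posedness}\label{sec:wp}
For \(\beta\in(0,1]\) and \(\epsilon\in(0,1/2)\) we consider the following conditions.
\begin{enumerate}
\item[(H1)] All \(\psi_x\) are dominated by one trace class operator \(Q\).
\item[(H2)] There is a pseudometric \(\rho(x,x')\le1\wedge\|x-x'\|\) such that any \(\psi_{x'}\) and \(\psi_x\) have a difference exponent with
\[
|\phi_{x,x'}(\xi)|\le C\rho(x,x')^\beta\big(1+\re\psi_x(\xi)\big)^{1-\epsilon}\big(1+\la Q\xi,\xi\ra\big)^\epsilon.
\]
\item[(H3)] One of the following holds.
\begin{enumerate}
\item[(a)] \(\rho(x,x')=1\wedge\|x-x'\|\), and there is an exponent \(\psi^\circ\) such that, for all \(x\), \(\psi_x-\psi^\circ\) is an exponent and \(\re\psi_x\le C(1+\re\psi^\circ)\).
\item[(b)] \(\rho(S_tx,x)\le C\sqrt t\) for all \(x\) and all \(t\le1\).
\end{enumerate}
\item[(H4)] The eigenvalues \(\lambda_j\) of \(\int_0^1S_tQS_t^*\dd t\) satisfy \(\sum_j\lambda_j^\epsilon<\infty\).
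\end{enumerate}
The bound in (H2) follows from the same bound with \(\epsilon=0\). Condition (H3) is automatic if \(A=0\), and (H4) is automatic in finite dimensions.

\begin{theorem}\label{thm:H}
Let \(\beta\in(0,1]\) and suppose that \textup{(H1)--(H4)} hold with \(\epsilon=(\beta/50)^2\). Then the MP \((A,\psi,K')\) is well-posed. If \(K'=0\), the Euler scheme converges in law to its solution.
\end{theorem}

We have not optimized \(\epsilon\). On \(\R^d\), a local version of (H2) is enough.

\begin{theorem}\label{thm:Rd}
Let \(\bH=\R^d\), let \(A\) be any matrix, and let \(b\) and \(x\mapsto\cov\psi_x\) be bounded. Let \(\beta\in(0,1]\) and \(\epsilon=(\beta/50)^2\). Suppose that each point has a neighborhood \(V\) and a constant \(C\) such that for all \(x,x'\in V\) there is a difference exponent with
\[
|\phi_{x,x'}(\xi)|\le C\|x-x'\|^\beta\big(1+\re\psi_x(\xi)\big)^{1-\epsilon}\big(1+\|\xi\|^2\big)^\epsilon,\qquad\xi\in\R^d.
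\]
Then the MP \((A,\psi,K')\) is well-posed.
\end{theorem}

\subsection{Applications}\label{sec:appl}
We call a Borel function \(k(x,y)\) \emph{admissible} if it is bounded between positive constants and H\"older continuous in \(x\), uniformly in \(y\). Throughout this section, any positive H\"older exponent is allowed.

\begin{corollary}\label{cor:k}
Let \(\nu\) be an arbitrary L\'evy measure on \(\R^d\), let \(k\) be admissible and let \(A\) be a matrix. The MP for \(\la Ax,\nabla f(x)\ra+\cK_0f(x)\) is well-posed in each of the following cases.
\begin{enumerate}
\item[\textup{(i)}] \(\cK_0\) is the operator \eqref{eq:basic}.
\item[\textup{(ii)}] \(\cK_0\) is the operator \eqref{eq:basic} with \(k(x,y)(1\wedge\|y\|)^{-\alpha(x)}\) in place of \(k(x,y)\). Here \(\alpha\colon\R^d\to[0,\bar\alpha]\) is H\"older continuous and \(\int(1\wedge\|y\|)^{2-\bar\alpha-\delta}\nu(\dd y)<\infty\) for some \(\delta>0\).
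\item[\textup{(iii)}] \(\cK_0f(x)=\int(f(x+y)-f(x)-\iota\mathbf 1_{\{\|y\|\le1\}}\la y,\nabla f(x)\ra)k(x,y)\nu(\dd y)\), where \(\iota\in\{0,1\}\) and
\begin{equation}\label{eq:sector}
\int_{\|y\|\le1}\big|\sin\la\xi,y\ra-\iota\la\xi,y\ra\big|\nu(\dd y)\le C+C\int(1-\cos\la\xi,y\ra)\nu(\dd y).
\end{equation}
\end{enumerate}
\end{corollary}

By scaling along rays, \eqref{eq:sector} holds for every \(\alpha\)-stable L\'evy measure with \(\alpha\ne1\) and \(\iota=\mathbf 1_{\{\alpha>1\}}\). In the next result the jump kernels at different points may be mutually singular, and no rank condition is imposed on \(A\) and \(G\).

\begin{corollary}\label{cor:sde}
Let \(L\) be a symmetric L\'evy process in \(\R^m\) whose characteristic exponent satisfies \(\psi(\zeta)\le C(\|\zeta\|/\|\xi\|)^{\delta}(1+\psi(\xi))\) for \(0<\|\zeta\|\le\|\xi\|\) and some \(\delta>0\). Let \(\sigma\colon\R^d\to\R^{m\times m}\) be bounded and H\"older continuous, with bounded inverse. For all \(A\in\R^{d\times d}\) and \(G\in\R^{d\times m}\), weak existence and uniqueness in law hold for
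\[
\dd Y_t=AY_t\dd t+G\sigma(Y_{t-})\dd L_t.
\]
\end{corollary}

We turn to parabolic SPDEs.

\begin{corollary}\label{cor:spde}
Let \(S\) be analytic. Let \(a_0\) be a positive operator and \(\nu\) a symmetric measure on \(\bH\setminus\{0\}\) such that \(a_0+\int y\otimes y\,\nu(\dd y)\) is of trace class, with eigenvalues that decay faster than every power. Let \(k\) be admissible and even in \(y\), and let \(\sigma\colon\bH\to L(\bH)\) be bounded and H\"older continuous, with bounded inverse. Then the MP with
\[
b=0,\qquad a(x)=a_0^{1/2}\sigma(x)\sigma(x)^*a_0^{1/2},\qquad K(x,\dd y)=k(x,y)\nu(\dd y)
\]
is well-posed.
\end{corollary}

Our proof also applies to rough Volterra equations, for which Hamaguchi \cite{Ham} proved uniqueness in law under a lower bound on the H\"older exponent.

\begin{corollary}\label{cor:volt}
Let \(h\in(0,1/2)\), let \(W\) be a Brownian motion in \(\R^d\), and let \(\sigma\colon\R^d\to\R^{d\times d}\) be bounded and H\"older continuous, with bounded inverse. Then uniqueness in law holds for \(Y_t=y+\int_0^t(t-s)^{h-1/2}\sigma(Y_s)\dd W_s\).
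\end{corollary}

\subsection{Counterexamples}\label{sec:counter}
\begin{theorem}\label{thm:counter}
In each of the following cases there are a symmetric L\'evy measure \(\nu\) with bounded support, a function \(k\) with values in \([1,2]\) and a constant \(b\) such that the MP with \(A=a=K'=0\) and \(K(x,\dd y)=k(x,y)\nu(\dd y)\) has more than one solution for some initial value.
\begin{enumerate}
\item[\textup{(i)}] The numbers \(\beta\in(0,1)\) and \(p\in(1,1/\beta)\) are given, and \(\bH=\ell^2\). The function \(k\) is even in \(y\) and uniformly \(\beta\)-H\"older in \(x\), conditions \textup{(H1)--(H3)} hold, and \(\lambda_j\le Cj^{-p}\).
\item[\textup{(ii)}] The number \(s\in[1,2)\) is given, \(\bH=\R^d\) with \(d\) large, and \(\sup_y\|k(\cdot,y)\|_{C^s}<\infty\). For \(s=1\) one can take \(d=5\).
\end{enumerate}
\end{theorem}

Thus decay faster than every power in (H4) allows all H\"older exponents, while no fixed power does. Part (ii) shows that \eqref{eq:sector} cannot be omitted, and that \(|\phi_{x,x'}|\) cannot be replaced by \(\re\phi_{x,x'}\) in Theorem \ref{thm:Rd}, even for \(\beta=1\).

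\section{Proofs}\label{sec:pf}
\subsection{Some Preparations}
In this section we work on \(\R^N\). No constant depends on \(N\). We write \(\hat g(\xi)=\int e^{i\la\xi,z\ra}g(z)\dd z\) and \(D_yg=g(\cdot-y)-g\). For an exponent \(\psi\) with triplet \((b,a,F)\), we set
\begin{align*}
L_\psi g&\triangleq-\la b,\nabla g\ra+\tfrac12\tr(a\nabla^2g)+\int\big(D_yg+\la y,\nabla g\ra\big)F(\dd y),\\
\Gamma_\psi(g)&\triangleq\tfrac12\la a\nabla g,\nabla g\ra+\tfrac12\int(D_yg)^2F(\dd y).
\end{align*}
The operator \(L_\psi\) is bounded from \(W^{2,1}\) to \(L^1\), it is the Fourier multiplier with symbol \(-\psi\), and \(L_\psi(g^2)=2gL_\psi g+2\Gamma_\psi(g)\). For a function \(\Psi\ge0\) let
\[
\cE_\Psi(g)\triangleq(2\pi)^{-N}\int\Psi(\xi)|\hat g(\xi)|^2\dd\xi.
\]
By Plancherel's theorem, \(\int\Gamma_\psi(g)\dd z=\cE_{\re\psi}(g)\) for real \(g\in W^{1,2}\).

\subsubsection{Differences of Generators}
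\begin{lemma}\label{lem:diff}
Let \(\Psi=c+\psi_*\), where \(c\ge0\) and \(\psi_*\) is a real-valued exponent. Let \(\phi\) be a difference exponent for \(\psi_1\) and \(\psi_2\). Suppose that \(\re\psi_2\le\Psi\) and \(|\phi|\le\delta^2\Psi\) with \(\delta\in[0,1]\), and set \(L\triangleq L_{\psi_1}-L_{\psi_2}\). There is a universal constant \(C\) with the following properties.
\begin{enumerate}
\item[\textup{(i)}] For real \(g_1,g_2\in W^{1,2}\) with \(\|g_1\|_2,\|g_2\|_2\le1\),
\[
\|L(g_1^2*g_2^2)\|_1\le C\delta\big(\cE_\Psi(g_1)+\cE_\Psi(g_2)\big).
\]
\item[\textup{(ii)}] Let \(p=g^2\) be a probability density with \(g\in W^{1,2}\) and \(\int\|z\|^2p(z)\dd z\le v\). If \(\cov\psi_1\), \(\cov\psi_2\) and \(\cov\psi_*\) have trace at most \(\theta\), then for all \(R>0\)
\[
\int_{\|z\|>7R}|L(p*p*p)|\,\dd z\le CR^{-2}\big(v\,\cE_\Psi(g)+\theta\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
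Write \(\cE=\cE_\Psi\). For bounded \(\chi\in C^1\), the product rule and the identity \(D_y(\chi g)=\chi(\cdot-y)D_yg+gD_y\chi\) give
\begin{equation}\label{eq:prod}
\cE(\chi g)\le2\|\chi\|_\infty^2\cE(g)+2\|\Gamma_{\psi_*}(\chi)\|_\infty\|g\|_2^2.
\end{equation}
If \(\|g\|_2\le1\), the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:hell}
\|D_y(g^2)\|_1\le2\|D_yg\|_2,\qquad\|\partial_y(g^2)\|_1\le2\|\partial_yg\|_2,
\end{equation}
where \(\partial_y\) is the derivative in the direction \(y\).

(i). The map \((g_1,g_2)\mapsto g_1^2*g_2^2\) is continuous from \(W^{1,2}\times W^{1,2}\) to \(W^{2,1}\). We may therefore assume that \(g_1,g_2\in C_c^\infty\). Let \(\pi(\dd u,\dd w)\) be the L\'evy measure of the coupled pair \((L^2,L^1-L^2)\), and write its Gaussian covariance as \(\sum_j(u_j,w_j)\otimes(u_j,w_j)\). Since \(D_{u+w}=D_u+D_w+D_uD_w\), we have
\[
L=L_\phi+L',\qquad L'\triangleq\sum_j\partial_{u_j}\partial_{w_j}+\int D_uD_w\,\pi(\dd u,\dd w).
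\]
In each term of \(L'\) we let the first factor act on \(g_1^2\) and the second on \(g_2^2\). By \eqref{eq:hell} and the Cauchy-Schwarz inequality,
\[
\|L'(g_1^2*g_2^2)\|_1\le8\sqrt{\cE_{\re\psi_2}(g_1)\,\cE_{\re\phi}(g_2)}\le8\delta\sqrt{\cE(g_1)\cE(g_2)}.
\]

To treat \(L_\phi\), take a Borel function \(f\) with values in \([-1,1]\), and set \(\chi(z)\triangleq\int f(z+z')g_2(z')^2\dd z'\). Then \(|\chi|\le1\), and \eqref{eq:hell} yields \(\Gamma_{\psi_*}(\chi)\le4\cE(g_2)\). Hence \(\cE(\chi g_1)\le2\cE(g_1)+8\cE(g_2)\) by \eqref{eq:prod}. Now
\[
\int fL_\phi(g_1^2*g_2^2)\dd z=\int\chi L_\phi(g_1^2)\dd z=2\int\chi g_1L_\phi g_1\,\dd z+2\int\chi\Gamma_\phi(g_1)\dd z.
\]
By Plancherel's theorem and \(|\phi|\le\delta^2\Psi\), the two terms on the right are bounded in absolute value by \(2\delta^2\sqrt{\cE(\chi g_1)\cE(g_1)}\) and \(2\delta^2\cE(g_1)\). This proves (i).

(ii). Choose a smooth \(\chi\) with values in \([0,1]\) which equals \(1\) for \(\|z\|\le R\), vanishes for \(\|z\|\ge2R\), and satisfies \(\|\nabla\chi\|\le2/R\). Let \(q\triangleq(\chi g)^2\). Then \(\|p-q\|_1\le1\wedge vR^{-2}\), and \(\cE(\chi g)\le2\cE(g)+4\theta R^{-2}\) by \eqref{eq:prod}. We have
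\[
L(p*p*p)=L(q*q*q)+(p-q)*L(p*p+p*q+q*q).
\]
By (i), the second term has \(L^1\)-norm at most \(CR^{-2}(v\cE(g)+\theta)\). The function \(q*q*q\) vanishes for \(\|z\|>6R\). Thus only jumps larger than \(R\) contribute to the first term on \(\{\|z\|>7R\}\). Their total intensity under \(\psi_1\) and \(\psi_2\) is at most \(2\theta R^{-2}\).
\end{proof}

\subsubsection{Entropy Production}
The next lemma is a form of the classical entropy production inequality. Let \(\operatorname{Ent}(p)\triangleq-\int p\log p\,\dd z\).

\begin{lemma}\label{lem:ent}
Let \((\psi_t)_{t\le1}\) be a measurable family of exponents, dominated by matrices with integrable trace. Let \(p_0\) be a non-degenerate Gaussian density, and define \(p_t\) by \(\hat p_t=\hat p_0\exp(-\int_0^t\psi_s\dd s)\). Then
\[
2\int_0^1\cE_{\re\psi_t}(\sqrt{p_t})\,\dd t\le\operatorname{Ent}(p_1)-\operatorname{Ent}(p_0).
\]
\end{lemma}

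\begin{proof}
Each \(p_t\) is the convolution of \(p_0\) with a probability measure. Hence its supremum, its \(W^{2,1}\)-norm and its Fisher information \(\int\|\nabla p_t\|^2/p_t\,\dd z\) are bounded by those of \(p_0\). In particular, \(t\mapsto p_t\) is absolutely continuous in \(L^1\) with derivative \(L_{\psi_t}p_t\). For \(r\in(1,2)\) we also get \(p_t^r\in W^{2,1}\), so \(\int L_{\psi_t}(p_t^r)\dd z=0\). Therefore
\[
\frac{\int p_0^r\dd z-\int p_1^r\dd z}{r-1}=\int_0^1\!\!\int\frac{L_{\psi_t}(p_t^r)-rp_t^{r-1}L_{\psi_t}p_t}{r-1}\,\dd z\,\dd t.
\]
If \((b_t,a_t,F_t)\) is the triplet of \(\psi_t\), the integrand equals
\[
\frac r2p_t^{r-2}\la a_t\nabla p_t,\nabla p_t\ra+\int\ell_r\big(p_t(\cdot-y),p_t\big)F_t(\dd y),
\]
where \(\ell_r(u,v)\triangleq(u^r-v^r-rv^{r-1}(u-v))/(r-1)\ge0\). As \(r\downarrow1\),
\[
\ell_r(u,v)\to u\log(u/v)-u+v\ge(\sqrt u-\sqrt v)^2.
\]
By Fatou's lemma, the lower limit of the double integral is at least \(2\int_0^1\cE_{\re\psi_t}(\sqrt{p_t})\dd t\). On the other hand, \((1-\int p_1^r\dd z)/(r-1)\le\operatorname{Ent}(p_1)\) because \(1-e^u\le-u\), and \((1-\int p_0^r\dd z)/(r-1)\to\operatorname{Ent}(p_0)\).
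\end{proof}

\subsection{Uniqueness for Mild Solutions}
We now prove uniqueness in a setting which includes singular kernels. Let \(\bU\) be another separable Hilbert space and let \((\psi_x)_{x\in\bH}\) be exponents on \(\bU\). Conditions (H1)--(H3) keep their meaning. Let \(B\colon(0,\infty)\to L(\bU,\bH)\) be strongly continuous with \(B_{t+s}=S_tB_s\), and set \(Q_t\triangleq B_tQB_t^*\). We assume that, for some \(\kappa\in(0,1]\),
\begin{equation}\label{eq:kappa}
\int_0^t\tr Q_s\,\dd s\le Ct^\kappa,\qquad t\le1.
\end{equation}
In (H4), the \(\lambda_j\) now denote the eigenvalues of \(\int_0^1Q_t\dd t\).

For a progressively measurable process \(Z\), we say that a \(\bU\)-valued semimartingale \(M\) has \emph{local exponent} \(\psi_Z\) if its differential characteristics, without truncation, are the triplet of \(\psi_{Z_t}\). By (H1) and \eqref{eq:kappa},
\begin{equation}\label{eq:mom}
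E\Big[\Big\|\int_u^vB_{t-r}\dd M_r\Big\|^2\,\Big|\,\cF_u\Big]\le C(t-u)^\kappa,\qquad u\le v\le t\le u+1.
\end{equation}
A \emph{mild solution} is a progressively measurable process \(X\) with \(X_t=S_tX_0+\int_0^tB_{t-s}\dd M_s\) a.s.\ for each \(t\), where \(M\) has local exponent \(\psi_X\).

\begin{proposition}\label{prop:mild}
Suppose that \eqref{eq:kappa} and \textup{(H1)--(H4)} hold with \(\epsilon=(\kappa\beta/50)^2\). Then, on any time interval starting at \(0\), all mild solutions with the same initial law have the same finite-dimensional distributions.
\end{proposition}

The proof takes the rest of this section. We use a small time step \(\tau\) and set
\[
\gamma\triangleq\beta/4,\qquad\Lambda\triangleq\tau^{-8\epsilon},\qquad t_0\triangleq\tau^{\kappa\gamma/4},\qquad R\triangleq t_0^{\kappa/4}.
\]
Here \(\Lambda\) is the loss in our regularity estimate, \(t_0\) is the time for which the coefficients are frozen, and \(R\) is the radius of localization. Since \(8\epsilon<\kappa^2\gamma^2/16\),
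\begin{equation}\label{eq:small}
\Lambda R^\gamma\to0\quad\text{and}\quad\Lambda t_0^{-1}\tau^{\kappa\gamma/2}\to0\qquad\text{as }\tau\to0.
\end{equation}
Constants \(C\) do not depend on \(\tau\) or on points of \(\bH\).

Let \((e_j)\) be an orthonormal eigenbasis for the \(\lambda_j\). Define the trace class operator \(\Sigma\) by \(\Sigma e_j=s_je_j\), where \(s_j\triangleq\sqrt{\lambda_j}+2^{-j}\).

We freeze the coefficients along the path \(t\mapsto\Theta_tx\), where \(\Theta_t\triangleq S_t\) in case (H3)(a) and \(\Theta_t\triangleq\operatorname{Id}\) in case (H3)(b). In the first case let \(\psi_x^\circ\) be \(\psi^\circ\) with its drift removed, and in the second case let \(\psi_x^\circ\triangleq\psi_x\). In both cases, for \(t\le1\),
\begin{gather}
\psi_x^\circ\text{ and }\psi_{\Theta_tx}-\psi_x^\circ\text{ are exponents dominated by }Q,\label{eq:comp}\\
\re\psi_{\Theta_tx}\le C(1+\re\psi_x^\circ),\label{eq:dom}\\
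\rho(S_tx,\Theta_tx)\le C\sqrt t,\qquad\rho(\Theta_tx,\Theta_tx')\le C\rho(x,x').\label{eq:flow}
\end{gather}

\subsubsection{An Estimate for the Frozen Process}
Fix \(x\in\bH\). For \(t\le1\), let \(p_t\) be the probability measure on \(\bH\) with
\[
\hat p_t(\xi)=\exp\Big(-\frac{\tau^2}6\la\Sigma\xi,\xi\ra-\frac13\int_0^t\psi_x^\circ(B_r^*\xi)\dd r\Big).
\]

\begin{lemma}\label{lem:frozen}
There is a Borel function \(I\colon(0,1]\to[0,\infty]\), depending on \(x\) and \(\tau\), with \(\int_0^1I(t)\dd t\le C\Lambda\) and the following property. Let \(I(t)<\infty\), \(x'\in\bH\) and \(\bar x=\Theta_ux\) with \(u\le1\). Then \((\psi_{\bar x}-\psi_{x'})(B_t^*\xi)\,\hat p_t(\xi)^3\) is the Fourier transform of a signed measure \(\eta\) on \(\bH\), and for all \(r>0\)
\begin{align}
|\eta|(\bH)&\le C\rho(\bar x,x')^{2\gamma}I(t),\label{eq:tv}\\
|\eta|(\|z\|>7r)&\le Cr^{-2}\big((\tau^2+t^\kappa)I(t)+\tau^{-4\epsilon}\tr Q_t\big).\label{eq:tail}
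\end{align}
\end{lemma}

\begin{proof}
For a large constant \(C_0\), set
\[
\Psi_t(\xi)\triangleq C_0\tau^{-4\epsilon}\big(1+\re\psi_x^\circ(B_t^*\xi)\big)+C_0\tau^2\la Q_t\xi,\xi\ra.
\]
Young's inequality gives \(v^{1-\epsilon}w^\epsilon\le\tau^{-4\epsilon}v+\tau^2w\) for \(v,w\ge0\). Hence (H2) and \eqref{eq:dom} imply
\begin{equation}\label{eq:Psi}
\re\psi_{\bar x}(B_t^*\xi)\le\Psi_t(\xi),\qquad|\phi_{\bar x,x'}(B_t^*\xi)|\le\rho(\bar x,x')^{4\gamma}\Psi_t(\xi).
\end{equation}

Let \(p_t^N\) be the density of the first \(N\) coordinates under \(p_t\), and let \(g_t^N\triangleq\sqrt{p_t^N}\). If \(\bH\) is finite-dimensional, we simply take \(N=\dim\bH\). Under \(p_1\) the \(j\)-th coordinate has variance at most \((\tau^2s_j+\lambda_j)/3\). Among densities with given coordinate variances, product Gaussians have the largest entropy. Thus Lemma \ref{lem:ent} and (H4) yield
\[
\int_0^1\cE_{\re\psi_x^\circ(B_t^*\cdot)}(g_t^N)\dd t\le\sum_j\log\Big(1+\frac{\lambda_j}{\tau^2s_j}\Big)\le C\sum_j\Big(\frac{\sqrt{\lambda_j}}{\tau^2}\Big)^{2\epsilon}\le C\tau^{-4\epsilon}.
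\]
Convolution does not increase the Fisher information in any direction. Comparing with the Gaussian density \(p_0^N\), we get
\[
\tau^2\int_0^1\cE_{\la Q_t\cdot,\cdot\ra}(g_t^N)\dd t\le\int_0^1\sum_j\frac{\la Q_te_j,e_j\ra}{s_j}\dd t\le\sum_j\sqrt{\lambda_j}\le C.
\]
By Fatou's lemma, \(I(t)\triangleq\liminf_N\cE_{\Psi_t}(g_t^N)\) satisfies \(\int_0^1I(t)\dd t\le C\Lambda\).

Linear maps preserve couplings. By \eqref{eq:Psi}, we can apply Lemma \ref{lem:diff} on the span of \(e_1,\dots,e_N\), with \(\psi_1=\psi_{x'}(B_t^*\cdot)\), \(\psi_2=\psi_{\bar x}(B_t^*\cdot)\) and \(\delta=\rho(\bar x,x')^{2\gamma}\). The second moment of \(p_t\) is at most \(C(\tau^2+t^\kappa)\). So the measure \(\eta^N\) with density \(L(p_t^N*p_t^N*p_t^N)\) satisfies \eqref{eq:tv} and \eqref{eq:tail} with \(\cE_{\Psi_t}(g_t^N)\) in place of \(I(t)\).

Pass to a subsequence which attains the lower limit. We regard the \(|\eta^N|\) as measures on \(\R^{\mathbb N}\) with the product topology, in which the closed balls of \(\bH\) are compact. They are bounded and tight, so along a further subsequence the positive and negative parts of \(\eta^N\) converge weakly. The limit \(\eta\) inherits \eqref{eq:tv} and \eqref{eq:tail}, because complements of closed balls are open. In particular, it is concentrated on \(\bH\). It has the required Fourier transform on the linear span of the \(e_j\), and hence everywhere by continuity.
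\end{proof}

\subsubsection{A Discrete Backward Equation}
For \(s\in[0,\tau]\), define the probability measure \(\mu_s^x\) and the signed measure \(\eta_s^{x,x'}\) by
\begin{align*}
\hat\mu_s^x(\xi)&\triangleq\exp\Big(-\frac{\tau^2}2\la\Sigma\xi,\xi\ra-\int_0^s\psi_{\Theta_{\tau-r}x}(B_r^*\xi)\dd r\Big),\\
\hat\eta_s^{x,x'}(\xi)&\triangleq(\psi_{\Theta_{\tau-s}x}-\psi_{x'})(B_s^*\xi)\,\hat\mu_s^x(\xi).
\end{align*}
By \eqref{eq:comp}, \(p_s*p_s*p_s\) is a convolution factor of \(\mu_s^x\). Hence, by Lemma \ref{lem:frozen}, \(\eta_s^{x,x'}\) exists and has total variation at most \(CI(s)\) whenever \(I(s)<\infty\). It depends measurably on its parameters, by a monotone class argument.

Let \(f\triangleq e^{i\la\xi_0,\cdot\ra}\), where \(\xi_0=u^{-1}\int_0^uS_r^*\xi\,\dd r\) for some \(\xi\in\bH\) and \(u\in(0,1]\). Such vectors \(\xi_0\) are dense in \(\bH\). They satisfy \(B_t^*\xi_0=u^{-1}\int_t^{t+u}B_r^*\xi\,\dd r\), so that \(\sup_{t\le1}\la Q_t\xi_0,\xi_0\ra<\infty\). From now on constants may depend on \(\xi_0\). By \eqref{eq:symb}, (H1) and (H2),
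\begin{equation}\label{eq:xi0}
|(\psi_x-\psi_{x'})(B_t^*\xi_0)|\le C\rho(x,x')^{2\gamma},\qquad t\le1.
\end{equation}
We define Borel functions with \(|U_n|\le1\) by
\[
U_0\triangleq f,\qquad U_{n+1}(x)\triangleq\int U_n(S_\tau x+z)\mu_\tau^x(\dd z).
\]
They correspond to an Euler-type scheme which receives a Gaussian kick with covariance \(\tau^2\Sigma\) after each step.

We next measure how sensitive one step is to the coefficients. Let \(w(y)\triangleq1+(\|y\|/R)^\gamma\). Let \(\cN_n\) be the infimum of all \(c\) with the following property: for every \(x\) there is a function \(J\ge0\) with \(\int_0^\tau J(s)\dd s\le c\) such that, for a.e.\ \(s\) and all \(x',y\in\bH\),
\begin{equation}\label{eq:N}
\Big|\int U_n(S_\tau x+y+z)\,\eta_s^{x,x'}(\dd z)\Big|\le J(s)\,\rho(\Theta_{\tau-s}x,x')^\gamma\,w(y).
\end{equation}

\begin{lemma}\label{lem:step}
Let \(M\) have local exponent \(\psi_Z\), and set \(Y_r\triangleq\int_0^rB_{\tau-u}\dd M_u\) for \(r\le\tau\). Let \(\zeta\) be an independent centered Gaussian variable with covariance \(\tau^2\Sigma\). Then, for all \(x\) and \(n\),
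\[
\big|E[U_n(S_\tau x+Y_\tau+\zeta)]-U_{n+1}(x)\big|\le C\cN_n\sup_{r\le\tau}E\big[\rho(\Theta_rx,Z_r)^2\big]^{\gamma/2}.
\]
\end{lemma}

\begin{proof}
It\^o's formula for the bounded process \(e^{i\la\xi,Y_r\ra}\hat\mu^x_{\tau-r}(\xi)\) gives
\[
E\big[e^{i\la\xi,Y_\tau+\zeta\ra}\big]-\hat\mu_\tau^x(\xi)=\int_0^\tau E\big[e^{i\la\xi,Y_{\tau-s}\ra}\,\hat\eta_s^{x,Z_{\tau-s}}(\xi)\big]\dd s.
\]
Both sides are Fourier transforms of finite signed measures, which must therefore coincide. We integrate \(U_n(S_\tau x+\cdot)\) against them and use \eqref{eq:N}. This gives the bound \(\cN_n\sup_rE[\rho(\Theta_rx,Z_r)^\gamma w(Y_r)]\). By \eqref{eq:mom} and \(\tau^\kappa\le R^2\), we have \(E[w(Y_r)^2]\le C\). H\"older's inequality completes the proof.
\end{proof}

\subsubsection{The Regularity Estimate}
\begin{lemma}\label{lem:reg}
If \(\tau\) is small enough, then \(\cN_n\le C\Lambda\tau/t_0\) for all \(n\ge0\).
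\end{lemma}

\begin{proof}
Fix \(n\) and \(x\), and let \(I\) be the function of Lemma \ref{lem:frozen} for this \(x\). Set \(m_0\triangleq\lfloor t_0/\tau\rfloor\), \(x_j\triangleq\Theta_{j\tau}x\), and
\[
P_jG(z)\triangleq\int G(S_\tau z+z')\mu_\tau^{x_j}(\dd z'),\qquad V_j\triangleq U_{n-j+1}-P_jU_{n-j}.
\]
Apply Lemma \ref{lem:step} at the point \(z\), with the deterministic process \(Z_r=\Theta_rx_j\). Together with \eqref{eq:flow}, it shows that
\begin{equation}\label{eq:V}
|V_j(z)|\le C\cN_{n-j}\,\rho(z,x_j)^\gamma.
\end{equation}
For \(0\le m\le n\wedge(m_0-1)\), we have the Duhamel formula
\begin{equation}\label{eq:duh}
U_n=\sum_{j=0}^{m-1}P_1\cdots P_jV_{j+1}+P_1\cdots P_mU_{n-m}.
\end{equation}
We insert it into the left-hand side of \eqref{eq:N}, and abbreviate \(\bar\rho\triangleq\rho(\Theta_{\tau-s}x,x')\).

\emph{Step 1: The kernels.} Let \(j\le m\) and \(t\triangleq j\tau+s\le t_0\). For bounded Borel \(G\),
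\begin{align*}
&\int(P_1\cdots P_jG)(S_\tau x+y+z)\,\eta_s^{x,x'}(\dd z)\\
&\qquad=\int G(S_{(j+1)\tau}x+S_{j\tau}y+z)\,\eta_{s,j}(\dd z),
\end{align*}
where \(\hat\eta_{s,j}(\xi)=\hat\eta_s^{x,x'}(S_{j\tau}^*\xi)\prod_{l=1}^j\hat\mu_\tau^{x_l}(S^*_{(j-l)\tau}\xi)\). Since \(B_r^*S_u^*=B_{r+u}^*\), this Fourier transform is the product of \((\psi_{\Theta_{\tau-s}x}-\psi_{x'})(B_t^*\xi)\) and
\[
\exp\Big(-\frac{\tau^2}2\sum_{l=0}^j\la\Sigma S_{l\tau}^*\xi,S_{l\tau}^*\xi\ra-\int_0^t\psi_{\Theta_{(j+1)\tau-r}x}(B_r^*\xi)\dd r\Big).
\]
By \eqref{eq:comp}, the exponential equals \(\hat p_t(\xi)^3\hat\vartheta(\xi)\) for a probability measure \(\vartheta\). The second moment of \(\vartheta\) is at most \(C(j\tau^2+t^\kappa)\le CR^4\), so \(\vartheta(\|z\|>R)\le CR^2\). Lemma \ref{lem:frozen} now yields
\[
|\eta_{s,j}|(\bH)\le C\bar\rho^{2\gamma}I(t),\qquad|\eta_{s,j}|(\|z\|>8R)\le CI'(t),
\]
where \(I'(t)\triangleq R^2I(t)+R^{-2}\tau^{-4\epsilon}\tr Q_t\). Taking the geometric mean of these two bounds, we also get
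\[
|\eta_{s,j}|(\|z\|>8R)\le C\bar\rho^{\gamma}\sqrt{I(t)I'(t)}.
\]
By \eqref{eq:kappa}, \(\int_0^{t_0}I'\dd t\le C\Lambda R^2\). Consequently,
\begin{equation}\label{eq:int}
\int_0^{t_0}\big(R^\gamma I(t)+\sqrt{I(t)I'(t)}\big)\dd t\le C\Lambda R^\gamma.
\end{equation}

\emph{Step 2: The sum in \eqref{eq:duh}.} If \(\|z\|\le8R\), then \eqref{eq:flow} and \(\sqrt{t_0}\le R\) give
\[
\rho(S_{(j+1)\tau}x+S_{j\tau}y+z,\,x_{j+1})^\gamma\le C(R+\|y\|)^\gamma\le CR^\gamma w(y).
\]
For the other \(z\) we use \(\rho\le1\). By \eqref{eq:V} and Step 1, the \(j\)-th term of the sum contributes at most
\[
C\cN_{n-j-1}\big(R^\gamma I(t)+\sqrt{I(t)I'(t)}\big)\,\bar\rho^\gamma w(y),\qquad t=j\tau+s,
\]
to \eqref{eq:N}. We integrate over \(s\), sum over \(j\) and use \eqref{eq:int}. The total contribution to \(\int_0^\tau J(s)\dd s\) is at most \(C\Lambda R^\gamma\max_{l<n}\cN_l\), where the empty maximum is zero.

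\emph{Step 3: The last term in \eqref{eq:duh}.} If \(n<m_0\), we take \(m=n\). Then \(U_{n-m}=f\), and the term is bounded by \(|\hat\eta_{s,n}(\xi_0)|\le C\bar\rho^{\gamma}\), see \eqref{eq:xi0}. It contributes at most \(C\tau\) to \(\int_0^\tau J(s)\dd s\). If \(n\ge m_0\), we choose \(m<m_0\) such that \(\int_{m\tau}^{(m+1)\tau}I(t)\dd t\le C\Lambda/m_0\). As \(|U_{n-m}|\le1\), the term is bounded by \(C\bar\rho^\gamma I(m\tau+s)\). It then contributes at most \(C\Lambda\tau/t_0\).

Since \(x\) was arbitrary, we have shown that
\[
\cN_n\le C\Lambda R^\gamma\max_{l<n}\cN_l+C\Lambda\tau/t_0.
\]
By \eqref{eq:small}, \(C\Lambda R^\gamma\le1/2\) for small \(\tau\). The claim follows by induction on \(n\).
\end{proof}

\subsubsection{Proof of Proposition \ref{prop:mild}}
Let \(X\) be a mild solution, \(T\in(0,1]\) and \(\tau=T/n\). Take independent centered Gaussian variables \(\zeta_l\) with covariance \(\tau^2\Sigma\), independent of everything else, and set
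\[
\tilde X_j\triangleq X_{j\tau}+\sum_{l=1}^jS_{(j-l)\tau}\zeta_l,\qquad j\le n.
\]
Then \(E\|\tilde X_j-X_{j\tau}\|^2\le C\tau\) and
\[
\tilde X_{j+1}=S_\tau\tilde X_j+\int_{j\tau}^{(j+1)\tau}B_{(j+1)\tau-u}\dd M_u+\zeta_{j+1}.
\]
Let \(\mathscr G_j\triangleq\cF_{j\tau}\vee\sigma(\zeta_1,\dots,\zeta_j)\). By \eqref{eq:mom} and \eqref{eq:flow}, for \(r\le\tau\),
\[
E\big[\rho(\Theta_r\tilde X_j,X_{j\tau+r})^2\,\big|\,\mathscr G_j\big]\le C\big(\tau^\kappa+\|\tilde X_j-X_{j\tau}\|^2\big).
\]
We apply Lemma \ref{lem:step} conditionally on \(\mathscr G_j\), with \(x=\tilde X_j\) and \(Z_r=X_{j\tau+r}\). This gives
\[
E\big|E[U_{n-j-1}(\tilde X_{j+1})|\mathscr G_j]-U_{n-j}(\tilde X_j)\big|\le C\cN_{n-j-1}\tau^{\kappa\gamma/2}.
\]
Summing over \(j<n\), and using Lemma \ref{lem:reg} and \eqref{eq:small}, we obtain
\[
E\big|E[f(X_T)|\cF_0]-U_n(X_0)\big|\le C\Lambda t_0^{-1}\tau^{\kappa\gamma/2}+C\sqrt\tau\xrightarrow{n\to\infty}0.
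\]
The same holds for the shifted process \(X_{t+\cdot}\), which is again a mild solution. Thus, for bounded \(\cF_t\)-measurable \(G\),
\[
E\big[Ge^{i\la\xi_0,X_{t+T}\ra}\big]=\lim_{n\to\infty}E\big[G\,U_n(X_t)\big].
\]
The functions \(U_n\) do not depend on the solution, and the vectors \(\xi_0\) are dense. By induction on the number of time points, this identity determines the finite-dimensional distributions. \qed

\subsection{Proof of Theorem \ref{thm:H}}
\begin{lemma}\label{lem:ex}
Suppose that \(K'=0\), that \textup{(H1)} holds, and that \(x\mapsto\psi_x(\xi)\) is continuous for each \(\xi\). Then the Euler schemes are tight in \(D([0,\infty),\bH)\), and every limit point solves the MP.
\end{lemma}

\begin{proof}
We use a dilation, as in \cite{HS}. By Sz.-Nagy's theorem there is a \(C_0\)-group \((G_t)\) on a separable Hilbert space containing \(\bH\) such that \(S_t=\Pi G_t\) on \(\bH\), where \(\Pi\) is the orthogonal projection onto \(\bH\). Then \(X^n_t=\Pi G_t(x+N^n_t)\) with \(N^n\triangleq\int_0^\cdot G_{-s}\dd M^n_s\). By (H1), the processes \(N^n\) satisfy Aldous' condition. Moreover, for each orthogonal projection \(\pi\),
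\[
E\sup_{t\le T}\|(\operatorname{Id}-\pi)N^n_t\|^2\le C_T\int_0^T\|(\operatorname{Id}-\pi)G_{-s}Q^{1/2}\|_{\mathrm{HS}}^2\dd s.
\]
The right-hand side is finite, and it tends to zero along finite rank projections increasing to the identity. Hence \((N^n)\) and \((X^n)\) are tight.

Let \(\xi\in D(A^*)\) and \(\bar X^n_s\triangleq X^n_{\lfloor ns\rfloor/n}\). The process
\[
e^{i\la\xi,X^n\ra}-\int_0^\cdot e^{i\la\xi,X_s^n\ra}\big(i\la X_s^n,A^*\xi\ra-\psi_{\bar X^n_s}(\xi)\big)\dd s
\]
is a martingale. By continuity and the uniform second moments, this property passes to every limit point \(X\), with \(X\) in place of both \(X^n\) and \(\bar X^n\). It is equivalent to the MP by \cite[Theorem II.2.42]{JS}.
\end{proof}

Assume first that \(K'=0\). By (H2) and \eqref{eq:symb}, Lemma \ref{lem:ex} applies and gives existence. Now take any solution. For \(\xi\in D(A^*)\), the process \(\la X-X_0,\xi\ra-\int_0^\cdot\la X_s,A^*\xi\ra\dd s\) is a semimartingale with local exponent \(u\mapsto\psi_X(u\xi)\), again by \cite[Theorem II.2.42]{JS}. Since \(Q\) is of trace class, these processes are the projections of an \(\bH\)-valued semimartingale \(M\) with local exponent \(\psi_X\). Thus \(X\) is an analytically weak solution of \(\dd X=AX\dd t+\dd M\), and hence \(X_t=S_tX_0+\int_0^tS_{t-s}\dd M_s\), see \cite[Section 9.3]{PZ}. Proposition \ref{prop:mild}, with \(\bU=\bH\), \(B=S\) and \(\kappa=1\), gives uniqueness. The convergence of the Euler scheme follows from Lemma \ref{lem:ex}.

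For general \(K'\) we use interlacing. Let \(P_x\) be the solutions for \(K'=0\), and set \(\lambda(x)\triangleq K'(x,\bH)\). A solution is obtained by running these and adding jumps according to \(K'\), at the bounded rate \(\lambda\).

Conversely, take any solution started at \(x\). On an extended space, mark a jump \(y\) from a point \(z\) with probability \(\dd K'(z,\cdot)/\dd(K+K')(z,\cdot)\), evaluated at \(y\). The marked and unmarked jumps then have the compensating kernels \(K'\) and \(K\). Let \(\sigma\) be the time of the first marked jump. The process \(\mathbf 1_{\{t<\sigma\}}\exp(\int_0^t\lambda(X_s)\dd s)\) is a martingale. By Girsanov's theorem, \(X\) solves the MP with \(K'=0\) on \([0,t]\) under the measure with this density. Therefore
\[
E[G\mathbf 1_{\{t<\sigma\}}]=E^{P_x}\Big[G\exp\Big(-\int_0^t\lambda(X_s)\dd s\Big)\Big]
\]
for bounded functionals \(G\) of the path up to time \(t\). Together with the compensator of the marked jumps, this determines the law of \((\sigma,X_{\cdot\wedge\sigma})\). We repeat the argument conditionally after each marked jump. Since these jumps do not accumulate, the law of \(X\) is determined. \qed

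\subsection{Proof of Theorem \ref{thm:Rd}}
By the interlacing argument above, we may assume that \(K'=0\). Condition (H1) holds with \(Q\) a large multiple of the identity, and existence follows from Lemma \ref{lem:ex}.

Around a given point, choose a closed ball \(V\) of diameter at most \(1\) on which the hypothesis holds. Let \(\pi\) be the nearest point projection onto \(V\). The family \((\psi_{\pi(x)})\) satisfies (H2) with \(\rho(x,x')\triangleq\|\pi(x)-\pi(x')\|\). The local Lipschitz constant of \(\pi\) at \(z\) is at most \(C/(1+\|z\|)\), while \(\|Az\|\le C\|z\|\). Hence \(\rho(S_tx,x)\le Ct\), which gives (H3)(b). By Theorem \ref{thm:H}, the MP for this family is well-posed. Its generator agrees with \(\cK\) on \(V\). The localization principle \cite[Theorems 4.6.1 and 4.6.2]{EK} states that an MP has at most one solution if, near each point, its generator agrees with that of a well-posed MP. This concludes the proof. \qed

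\subsection{Proofs of the Corollaries}
\begin{proof}[Proof of Corollary \ref{cor:k}]
We put the jumps with \(\|y\|>1\) into \(K'\), use the coupling (C2) for the others, and apply Theorem \ref{thm:Rd}. Let \(\beta\) be a common H\"older exponent of the coefficients. All integrals below are over \(\{\|y\|\le1\}\).

In case (i), \(|\phi_{x,x'}(\xi)|\le C\|x-x'\|^\beta\int(1-\cos\la\xi,y\ra)\nu(\dd y)\). This gives \eqref{eq:intro}, because \(k\) is bounded below. In case (iii) the same bound holds for \(\re\phi_{x,x'}\), and the imaginary part is bounded by means of \eqref{eq:sector}.

In case (ii), write \(k_x(y)\triangleq k(x,y)\|y\|^{-\alpha(x)}\). On a small ball, on which \(\alpha\) oscillates by at most \(\epsilon\delta/2\), we have
\begin{align*}
|k_x(y)-k_{x'}(y)|&\le C\|x-x'\|^\beta\big(1+\big|\log\|y\|\big|\big)\|y\|^{-\epsilon\delta/2}k_x(y)\\
&\le C\|x-x'\|^\beta\|y\|^{-\epsilon\delta}k_x(y).
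\end{align*}
By H\"older's inequality,
\[
|\phi_{x,x'}(\xi)|\le C\|x-x'\|^\beta\psi_x(\xi)^{1-\epsilon}\Big(\|\xi\|^2\int\|y\|^{2-\delta}k_x(y)\nu(\dd y)\Big)^\epsilon.
\]
The last integral is bounded by assumption.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sde}]
We put the jumps of \(L\) larger than \(1\) into \(K'\). The exponent of the remaining part of \(L\) lies between \(\psi-C\) and \(\psi\). For \(x'\) close to \(x\), we have \(\|(\sigma(x')-\sigma(x))^*G^*\xi\|\le C\|x-x'\|^\beta\|\sigma(x)^*G^*\xi\|\). So the coupling (C1) gives \eqref{eq:intro} locally, with the exponent \(1\wedge\beta\delta\). The claim follows from Theorem \ref{thm:Rd} and the equivalence of weak solutions and solutions of the MP, see \cite[Theorem III.2.26]{JS}.
\end{proof}

For the other two corollaries we need a lemma of a kind that is known in control theory, see \cite{Op}.

\begin{lemma}\label{lem:spec}
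Suppose that \(B\) extends holomorphically to a sector around \((0,\infty)\), with \(\|B_z\|^2\le C|z|^{\kappa-1}\) for \(|z|\le2\). If the eigenvalues \(q_j\) of \(Q\) decay faster than every power, then so do the eigenvalues \(\lambda_j\) of \(\int_0^1Q_t\dd t\).
\end{lemma}

\begin{proof}
Split \([2^{-n},1]\) into at most \(Cn\) intervals, each of length at most a small multiple of its distance from \(0\). By Cauchy's estimates, on each of them \(B_t\) differs from a polynomial of degree \(n\) by at most \(C2^{-n}t^{(\kappa-1)/2}\). Apply the coefficients of these polynomials to the first \(n\) eigenvectors of \(Q\), and let \(\pi\) be the projection onto the span of the resulting vectors. Its rank is at most \(Cn^3\). With the eigenvalues in decreasing order, we get
\[
\sum_{j>Cn^3}\lambda_j\le\int_0^1\|(\operatorname{Id}-\pi)B_tQ^{1/2}\|_{\mathrm{HS}}^2\dd t\le C2^{-\kappa n}+C\sum_{j>n}q_j.\qedhere
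\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spde}]
Condition (H1) holds with a multiple of \(a_0+\int y\otimes y\,\nu(\dd y)\). For (H2), use (C1) for the Gaussian part and (C2) for the jumps. Condition (H3)(a) holds with the triplet \((0,ca_0,c\nu)\) for a small \(c>0\). Finally, (H4) follows from Lemma \ref{lem:spec} with \(B=S\).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:volt}]
We use the Markovian lift of \cite{CC}. Write \(t^{h-1/2}=\int_0^\infty e^{-ut}m(\dd u)\) with \(m(\dd u)=c\,u^{-h-1/2}\dd u\). Set
\[
\bH\triangleq L^2\big((1+u)^{(1-h)/2}m(\dd u);\R^d\big),\qquad\bU\triangleq\R^d,
\]
and let \((S_tx)(u)\triangleq e^{-ut}x(u)\) and \((B_tv)(u)\triangleq e^{-ut}v\). The map \(\ell(x)\triangleq\int x\,\dd m\) is bounded on \(\bH\), because \(\int(1+u)^{-(1-h)/2}\dd m<\infty\). Also, \(\|B_z\|^2\le C(\re z)^{3h/2-1}\) for \(0<\re z\le2\). Thus \eqref{eq:kappa} holds with \(\kappa=3h/2\), and (H4) holds by Lemma \ref{lem:spec}. The exponents \(\psi_x(\xi)\triangleq\frac12\|\sigma(y+\ell(x))^*\xi\|^2\) satisfy (H1), (H2) and (H3)(a). If \(Y\) is a solution, then \(X_t\triangleq\int_0^tB_{t-s}\sigma(Y_s)\dd W_s\) satisfies \(Y_t=y+\ell(X_t)\). Hence \(X\) is a mild solution, and Proposition \ref{prop:mild} applies.
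\end{proof}

\subsection{Proof of Theorem \ref{thm:counter}}
Both examples pass one bit of information from infinitely small scales to large ones. One coordinate of \(x\), denoted by \(t\), has drift \(1\) and no jumps. The other coordinates have no drift, and their jumps are arranged in blocks \(j\ge j_0\).

Take \(\chi\in C_c^\infty((1,2))\) with \(0\le\chi\le1\) and \(\int\chi=1/2\), and set \(\chi_j(t)\triangleq\chi(2^jt)\), so that \(\int\chi_j=2^{-j-1}\). Block \(j\) uses the intensity
\[
k_j(x)\triangleq1+\delta_j\chi_j(t)\Phi_{j+1}(x),
\]
where \(\delta_j\in(0,1]\), and \(\Phi_{j+1}\) is continuous with values in \([0,1]\). For \(\theta\in\{0,1\}\), let \(P^\theta\) be the law of the process with independent increments which starts at \(0\) and has all \(\Phi_j\) replaced by \(\theta\). In both examples we will show that
\begin{equation}\label{eq:bit}
P^\theta\big(\Phi_j(X_t)\ne\theta\text{ for some }t\in[2^{1-j},2^{2-j}]\big)\le C2^{-j},\qquad j>j_0,
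\end{equation}
where \(C\) does not depend on \(j_0\).

This implies the theorem. Let \(\Omega_\theta\) be the event that none of the failures in \eqref{eq:bit} occurs. For large \(j_0\) we have \(P^\theta(\Omega_\theta)>1/2\). Up to the first failure, \(P^\theta\) solves the MP. If the MP were well-posed, we could continue from that time with its measurable family of solutions. So the unique solution started at \(0\) would give probability greater than \(1/2\) to each of the disjoint events \(\Omega_0\) and \(\Omega_1\), which is impossible. As solutions exist by Lemma \ref{lem:ex}, uniqueness fails for some initial value.

(i). Let \(N_j\triangleq2^{mj}\) for a large integer \(m\), let \(\bH\triangleq\R\oplus\bigoplus_j\R^{N_j}\), and let \(\delta_j\triangleq4^jN_j^{-1/2}\). Each coordinate of the \(j\)-th component \(x^j\) jumps by \(\pm N_j^{-p/2}\), each sign at rate \(k_j(x)/2\). Then (H1) holds with an operator whose \(n\)-th eigenvalue is at most \(Cn^{-p}\). Take a smooth non-decreasing \(\varphi\) which is \(0\) on \((-\infty,1/3]\) and \(1\) on \([2/3,\infty)\), and set
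\[
\Phi_j(x)\triangleq\varphi\big(2^{j+1}\delta_j^{-1}(N_j^{p-1}\|x^j\|^2-t)\big).
\]
Under \(P^\theta\), the process \(N_j^{p-1}\|X_t^j\|^2-t-\theta\delta_j\int_0^t\chi_j\) is an average of \(N_j\) independent martingales whose variances are bounded on \([0,1]\). Thus, for \(t\in[2^{1-j},1]\), the argument of \(\varphi\) is \(\theta\) plus a martingale with second moment at most \(C4^j\delta_j^{-2}N_j^{-1}=C4^{-j}\). Doob's inequality gives \eqref{eq:bit}.

Wherever \(\chi_j\nabla\Phi_{j+1}\ne0\), we have \(N_{j+1}^{p-1}\|x^{j+1}\|^2\le2\). Hence \(\|\nabla k_j\|_\infty\le C2^jN_j^{(p-1)/2}\). The \(\beta\)-H\"older constant of \(k_j\) is therefore at most
\[
\delta_j^{1-\beta}\|\nabla k_j\|_\infty^\beta\le C4^jN_j^{(p\beta-1)/2}.
\]
This is bounded in \(j\) if \(m\) is large, because \(p\beta<1\). Condition (H2) follows from (C2), and (H3) holds because \(A=0\).

(ii). Choose \(u\in(1,2/s)\) and then an integer \(n\ge2\) such that
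\begin{equation}\label{eq:dim}
(2-su)u^n>2.
\end{equation}
For \(s=1\) we can take \(u=8/5\) and \(n=4\). Let \(d=n+1\), and index the coordinates other than \(t\) by the residues \([j]\) modulo \(n\). Set
\[
r_j\triangleq2^{-\lceil u^j\rceil},\qquad\delta_j\triangleq r_{j+1}^s,\qquad c_j\triangleq2^j/\delta_j.
\]
Block \(j\) acts on the coordinate \([j]\). It makes jumps \(+r_j\) at rate \(c_jk_j(x)\) and jumps \(-r_j\) at rate \(c_j\), and all jumps are compensated. The numbers
\[
c_jr_j^2\le C2^j2^{-(2-su)u^j}
\]
are summable, so the rates \(c_j\) define a symmetric L\'evy measure. Take a smooth \(1\)-periodic \(\varphi\) with values in \([0,1]\), which is \(0\) within distance \(1/8\) of \(\mathbb Z\) and \(1\) within distance \(1/8\) of \(\mathbb Z+1/2\). Set \(\Phi_j(x)\triangleq\varphi(x_{[j]}/r_j)\). Then
\[
\|k_j-1\|_{C^s}\le C\delta_j(2^j\vee r_{j+1}^{-1})^s\le C.
\]

Under \(P^\theta\), block \(l\) contributes to its coordinate an integer multiple of \(r_l\), minus the compensator \(\theta r_l2^l\int_0^t\chi_l\). Consider the coordinate \([j]\) at a time \(t\in[2^{1-j},2^{2-j}]\). The blocks \(l\le j-n\) contribute multiples of \(r_j\), because their compensators are still zero. Block \(j\) contributes \(-\theta r_j/2\) modulo \(r_j\). The blocks \(l\ge j+n\) contribute a martingale. By Doob's inequality, the probability that its modulus exceeds \(r_j/8\) before time \(1\) is at most
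\[
Cr_j^{-2}\sum_{l\ge j+n}c_lr_l^2\le C2^j2^{-((2-su)u^n-2)u^j}.
\]
By \eqref{eq:dim}, this proves \eqref{eq:bit}. \qed

\begin{thebibliography}{99}
\bibitem{ABGP} S. R. Athreya, R. F. Bass, M. Gordina and E. A. Perkins, Infinite dimensional stochastic differential equations of Ornstein-Uhlenbeck type, \emph{Stochastic Process. Appl.} 116 (2006).
\bibitem{BB} R. Ba\~nuelos and K. Bogdan, L\'evy processes and Fourier multipliers, \emph{J. Funct. Anal.} 250 (2007).
\bibitem{Bass} R. F. Bass, Uniqueness in law for pure jump Markov processes, \emph{Probab. Theory Related Fields} 79 (1988).
\bibitem{BC} R. F. Bass and Z.-Q. Chen, Systems of equations driven by stable processes, \emph{Probab. Theory Related Fields} 134 (2006).
\bibitem{BT} R. F. Bass and H. Tang, The martingale problem for a class of stable-like processes, \emph{Stochastic Process. Appl.} 119 (2009).
\bibitem{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin, Disorder, entropy and harmonic functions, \emph{Ann. Probab.} 43 (2015).
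\bibitem{CC} P. Carmona and L. Coutin, Fractional Brownian motion and the Markov property, \emph{Electron. Commun. Probab.} 3 (1998).
\bibitem{Cr} D. Criens, Cylindrical martingale problems associated with L\'evy generators, \emph{J. Theoret. Probab.} 32 (2019). Numbering refers to the arXiv version.
\bibitem{EK} S. N. Ethier and T. G. Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.
\bibitem{GS} T. Grzywny and K. Szczypkowski, Heat kernels of non-symmetric L\'evy-type operators, \emph{J. Differential Equations} 267 (2019).
\bibitem{GMS} N. Guillen, C. Mou and A. \'Swi\c{e}ch, Coupling L\'evy measures and comparison principles for viscosity solutions, \emph{Trans. Amer. Math. Soc.} 372 (2019).
\bibitem{Ham} Y. Hamaguchi, Weak well-posedness of stochastic Volterra equations with completely monotone kernels and nondegenerate noise, \emph{Ann. Appl. Probab.} 35 (2025).
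\bibitem{Han} Y. Han, Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full H\"older regime, arXiv:2611.07310 (2026).
\bibitem{HS} E. Hausenblas and J. Seidler, Stochastic convolutions driven by martingales: maximal inequalities and exponential integrability, \emph{Stoch. Anal. Appl.} 26 (2008).
\bibitem{Hoh} W. Hoh, The martingale problem for a class of pseudo differential operators, \emph{Math. Ann.} 300 (1994).
\bibitem{JS} J. Jacod and A. N. Shiryaev, \emph{Limit Theorems for Stochastic Processes}, 2nd ed., Springer, 2003.
\bibitem{KV} V. A. Kaimanovich and A. M. Vershik, Random walks on discrete groups: boundary and entropy, \emph{Ann. Probab.} 11 (1983).
\bibitem{KK} J. Kallsen and P. Kr\"uhner, On uniqueness of solutions to martingale problems: counterexamples and sufficient criteria, \emph{Electron. J. Probab.} 25 (2020).
\bibitem{KKS} V. Knopova, A. Kulik and R. L. Schilling, Construction and heat kernel estimates of general stable-like Markov processes, \emph{Dissertationes Math.} 569 (2021).
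\bibitem{Kol} V. N. Kolokoltsov, The L\'evy-Khintchine type operators with variable Lipschitz continuous coefficients generate linear or nonlinear Markov processes and semigroups, \emph{Probab. Theory Related Fields} 151 (2011).
\bibitem{Kom} T. Komatsu, On the martingale problem for generators of stable processes with perturbations, \emph{Osaka J. Math.} 21 (1984).
\bibitem{Ku} F. K\"uhn, \emph{L\'evy Matters VI}, Lecture Notes in Math. 2187, Springer, 2017.
\bibitem{MP} R. Mikulevi\v{c}ius and H. Pragarauskas, On the Cauchy problem for integro-differential operators in H\"older classes and the uniqueness of the martingale problem, \emph{Potential Anal.} 40 (2014).
\bibitem{Op} M. R. Opmeer, Decay of Hankel singular values of analytic control systems, \emph{Systems Control Lett.} 59 (2010).
\bibitem{PZ} S. Peszat and J. Zabczyk, \emph{Stochastic Partial Differential Equations with L\'evy Noise}, Cambridge University Press, 2007.
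\bibitem{Str} D. W. Stroock, Diffusion processes associated with L\'evy generators, \emph{Z. Wahrsch. Verw. Gebiete} 32 (1975).
\bibitem{SV} D. W. Stroock and S. R. S. Varadhan, \emph{Multidimensional Diffusion Processes}, Springer, 1979.
\bibitem{Z} L. Zambotti, An analytic approach to existence and uniqueness for martingale problems in infinite dimensions, \emph{Probab. Theory Related Fields} 118 (2000).
\end{thebibliography}

\end{document}
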